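\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{theon}{Theorem}
\newtheorem*{propn}{Proposition}
\newtheorem*{coron}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}

\DeclareMathOperator{\dist}{dist}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\go}{g_{\mathrm{o}}}

\title{Tangles and the cop number \protect\\ of graphs on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove that $g\,2^{-(1-o(1))\sqrt{\log_2 g}}$ cops can catch a robber on any connected graph of Euler genus $g$.
  The cop number is therefore sublinear in the genus, and Schroeder's conjecture holds in every large enough genus. The
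  proof uses a loose analogue, for embedded graphs, of the tangle-free hypothesis of Monk and Thomas: the cops play at
  the first scale at which a ball becomes tangled, and measure the territory of the robber by its topology rather than
  by its number of vertices.
\end{abstract}

\section*{Introduction}

This article is about the number of cops needed to catch a robber on a graph drawn on a closed surface. We show that
this number is negligible compared to the genus of the surface. All the earlier bounds that we know of are linear.

The main difficulty is that the genus controls neither the size of the graph, nor its degrees, nor its diameter. We deal
with this by following the topology of growing
neighbourhoods, a point of view also used in hyperbolic geometry.

\subsection*{Cops and robber on a surface}

All our graphs are finite and, unless stated otherwise, simple.

\begin{defi}
  Let $G$ be a connected graph. Some cops, and then a robber, choose starting vertices. The two sides then play in turn,
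  with full information, beginning with the cops. On a turn, each member of the side either stays put or moves along an
  edge. The robber is \emph{caught} when he shares a vertex with a cop. The \emph{cop number} $c(G)$ is the least
  number of cops who can be sure of catching him.
\end{defi}

Aigner and Fromme \cite{AF} proved that $c(G)\leq 3$ when $G$ is planar. For a graph of orientable genus $\go$, Quilliot
\cite{Q} obtained $c(G)\leq 2\go+3$. Schroeder \cite{S} lowered this to $\lfloor \frac32 \go\rfloor+3$, and conjectured
that
\begin{equation*}
  c(G)\leq \go+3 .
\end{equation*}
The conjecture holds for $\go\leq 3$, see Lehner \cite{L}. In large genus, Bowler, Erde, Lehner and Pitz \cite{BELP}
proved that $c(G)\leq \frac43\go+\frac{10}{3}$, and an improvement of the slope to about $1.27$ has been announced by
Erde and Lehner. Linear bounds for non-orientable surfaces can be found in \cite{CFJT}, and \cite{BM} surveys the
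subject.

We treat both kinds of surface at once. The \emph{Euler genus} of a closed connected surface $\Sigma$ is
$2-\chi(\Sigma)$, and that of a graph is the least Euler genus of a surface in which it embeds.

\begin{theon}[Theorem \ref{theo:main}]
  For any real number $0<a<1$, there is a constant $C_a$ such that every connected graph $G$ of Euler genus at most
  $g$, with $g\geq 2$, satisfies
  \begin{equation*}
    c(G)\leq C_a\, g\, 2^{-a\sqrt{\log_2 g}} .
  \end{equation*}
\end{theon}

Since the Euler genus is at most $2\go$, we obtain the following.

\begin{coron}
  The largest cop number of a connected graph of orientable genus $\go$ is $o(\go)$. In particular, Schroeder's
  conjecture is true for all sufficiently large $\go$.
\end{coron}

\subsection*{Tangle-free surfaces and tangle-free embeddings}

Inspired by a notion of Bordenave for regular graphs \cite{Bo}, Monk and Thomas \cite{MT} call a hyperbolic surface
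$L$-tangle-free when it contains no pair of pants or one-holed torus of total boundary length at most $2L$. We borrow
our terminology from their article, and our proof has two ideas in common with it, although we use none of its theorems.

The first is that the useful scale on a surface is the one at which a topologically complicated subsurface first
appears. This scale can be far larger than the length of the shortest loop. For a set $U$ of vertices of an embedded
graph, let $\gamma(U)$ be the Euler genus of a regular neighbourhood of the induced subgraph $G[U]$ (see Section
\ref{sec:genus}). Our threshold for being complicated is much higher than in \cite{MT}.

\begin{defi}
  \label{def:tangle}
  Let $G$ be embedded in a surface of Euler genus $g$. A set $U$ of vertices is a \emph{tangle} if
  $\gamma(U)>\frac g2$. The embedding is \emph{$R$-tangle-free} if no ball of radius smaller than $R$ is a tangle.
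\end{defi}

Take the largest integer $R$ for which the embedding is $R$-tangle-free. Then some ball of radius $R$ is a tangle, and
its complement is not. The cops thus have two ways of halving the genus available to the robber: they can hold him in a
set of diameter smaller than $R$, or shut him out of this ball. We prove that $o(g)$ cops can achieve one of the two, or
else confine him to a set of bounded genus.

The second idea has a counterpart in the proof of the improved collar theorem in \cite{MT}. When a growing neighbourhood touches
itself, two shortest segments meet and form an arc, and this arc uses up one unit of Euler characteristic. Monk and
Thomas stop at the first contact. We continue until the surface is exhausted, using the tree--cotree decomposition
\cite{E} to keep track of the contacts.

\begin{propn}[Proposition \ref{prop:tiles}]
  Let $Z$ be a non-empty set of vertices in a connected graph of Euler genus $g\geq 1$. The graph is covered by at most
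  $2(g+|Z|)$ \emph{tiles}. Each tile is fenced off by at most six geodesics issuing from $Z$, and its interior has
  bounded genus.
\end{propn}

\subsection*{Bounds in terms of the number of vertices}

Meyniel's conjecture \cite{F} predicts that $O(\sqrt n)$ cops suffice on a connected graph with $n$ vertices. The best
general bound that we know of is $n\,2^{-(1-o(1))\sqrt{\log_2 n}}$, due to Lu and Peng \cite{LP}, Scott and Sudakov
\cite{SS}, and Frieze, Krivelevich and Loh \cite{FKL}. Our theorem has the same form, with $g$ in place of $n$.

The use of randomly placed cops and of Hall's theorem along a geometric sequence of times, in Section \ref{sec:attack},
is taken from these articles. There, one first reduces to graphs of small diameter by guarding and deleting long
geodesics. This is not available to us, because deleting a long geodesic need not lower the genus. The tangle-free
scale, the tiles, and the cutting of crowded regions in Section \ref{sec:crowded} take the place of this reduction.

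\subsection*{What remains open}

Our constants are effective but large, so we do not prove Schroeder's conjecture in small genus. Mohar \cite{M,BM}
conjectures that the largest cop number in genus $g$ is $g^{1/2+o(1)}$, which would match the known lower bound, and we
are far from this. Note however that a graph of bounded degree with $n$ vertices has Euler genus $O(n)$. Any proof of our
theorem for some $a>1$ would therefore improve on \cite{LP,SS,FKL} for such graphs.

\subsection*{Outline of the paper}

\begin{itemize}
\item Section \ref{sec:geodesics}: geodesics can be guarded from afar.
\item Section \ref{sec:tiles}: embedded graphs are covered by few tiles.
\item Section \ref{sec:crowded}: crowded regions are cheap to cut.
\item Section \ref{sec:attack}: an uncrowded robber is trapped or driven outwards.
\item Section \ref{sec:end}: the cop number is sublinear in the genus.
\end{itemize}

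\section{Geodesics can be guarded from afar}
\label{sec:geodesics}

In this section we set up some notation and describe the two elementary manoeuvres of our cops.

Distances and diameters are always measured in the whole graph $G$, and $\B_r(x)$ is the set of vertices at distance at
most $r$ from $x$. A \emph{geodesic} is a shortest path. At time $t$, the robber moves to a vertex $x_t$, and then the
cops reply; their position at time $t$ is their position after this reply. Since $G$ is connected, the cops can walk to
any prescribed positions before starting a strategy.

The first lemma is that of Aigner and Fromme \cite{AF}, with the timing made explicit.

\begin{lemm}
  \label{lemm:guard}
  Let $P=(v_0,\ldots,v_\ell)$ be a geodesic. A cop who is on $v_0$ at time $s$ can play so that the robber is caught if
  $x_t=v_j$ for some $j$ and some $t\geq s+j$.
\end{lemm}

In particular, from time $s+\ell$ on, the robber cannot be on $P$ without being caught. We then say that $P$ is
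\emph{guarded}.

\begin{proof}
  At time $t\geq s$, the cop stands on the vertex of $P$ of index $\min\{\dist(v_0,x_t),\,t-s,\,\ell\}$. This index is
  $0$ at time $s$ and changes by at most one at each step. It is equal to $j$ when $x_t=v_j$ and $t\geq s+j$.
\end{proof}

The second lemma concerns cops who start away from the geodesic. It says that a bounded number of them can protect every
point of it almost as early as if they had run straight to that point.

\begin{lemm}
  \label{lemm:relay}
  Let $p$ be a vertex, $R\geq1$ an integer, and $P=(v_0,\ldots,v_\ell)$ a geodesic with $\dist(p,v_0)\leq 4R$. Nine cops
  who are on $p$ at time $0$ can play so that the robber is caught if, at some time $t$,
  \begin{equation*}
    x_t\in P \qquad\text{and}\qquad t\geq \dist(p,x_t)+R .
  \end{equation*}
\end{lemm}

\begin{proof}
  The function $u(j)=j-\dist(p,v_j)$ is non-decreasing. Since $j=\dist(v_0,v_j)$, it takes values in $[-4R,4R]$. We
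  split $P$ into at most nine subpaths according to the value of $\lfloor u(j)/R\rfloor$, and assign one cop to each.

  Consider a subpath with first vertex $v_i$. Its cop reaches $v_i$ at time $\dist(p,v_i)$, and then applies Lemma
  \ref{lemm:guard} to the subpath. This is enough, because any vertex $v_j$ of the subpath satisfies
  \begin{equation*}
    \dist(p,v_i)+(j-i)=\dist(p,v_j)+u(j)-u(i)<\dist(p,v_j)+R . \qedhere
  \end{equation*}
\end{proof}

\section{Embedded graphs are covered by few tiles}
\label{sec:tiles}

This section contains all the topology that we need. From now on, $G=(V,E)$ is a connected graph of Euler genus
$g\geq1$, embedded in a closed surface $\Sigma$ of Euler genus $g$. By minimality of $g$, the faces are discs. Chains and
homology groups have coefficients in $\mathbb{Z}/2\mathbb{Z}$.

\subsection{The genus of a set of vertices}
\label{sec:genus}

The space $H_1(\Sigma)$ has dimension $g$, and its intersection form is non-degenerate. For $U\subset V$, let $H(U)$ be
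the subspace spanned by the cycles of $G[U]$. We define $\gamma(U)$ to be the rank of the restriction of the
intersection form to $H(U)$.

\begin{lemm}
  \label{lemm:genus}
  The function $\gamma$ is non-decreasing for inclusion, and $\gamma(V)=g$. Moreover:
  \begin{enumerate}
  \item if $U$ and $U'$ are disjoint, then $\gamma(U)+\gamma(U')\leq g$;
  \item if $G[U]$ is connected, then its Euler genus is at most $\gamma(U)$.
  \end{enumerate}
\end{lemm}

\begin{proof}
  Monotonicity is clear, and $H(V)=H_1(\Sigma)$ because the faces are discs.

  If $U$ and $U'$ are disjoint, then $H(U)$ and $H(U')$ are orthogonal. They contain non-degenerate subspaces of
  dimensions $\gamma(U)$ and $\gamma(U')$, and two orthogonal non-degenerate subspaces are in direct sum.

  Finally, if $G[U]$ is connected, then $\gamma(U)$ is the rank of the intersection form of a regular neighbourhood of
  $G[U]$. Gluing a disc to each boundary component of this neighbourhood gives a closed surface of Euler genus
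  $\gamma(U)$ which contains $G[U]$.
\end{proof}

\subsection{Tiles}

Let $Z\subset V$ be non-empty. We grow a neighbourhood of $Z$ by joining each vertex outside $Z$ to one neighbour which
is closer to $Z$. This gives a spanning forest $F$. For a vertex $v$, let $z(v)\in Z$ be the root of its tree, and $P_v$
the path from $z(v)$ to $v$ in $F$. We call the paths $P_v$ the \emph{rays} from $Z$. They are geodesics, and the vertex
of index $j$ on a ray is at distance exactly $j$ from $Z$.

\begin{prop}
  \label{prop:tiles}
  There is a family of at most $2(g+|Z|)$ subgraphs of $G$, called \emph{tiles}, with the following properties. Each
  tile $D$ comes with at most six rays from $Z$, which form its \emph{fence}. The set of vertices of $D$ which are not
  on its fence is its \emph{interior} $D^\circ$.
  \begin{enumerate}
  \item[(i)] Every vertex and every edge of $G$ belongs to a tile.
  \item[(ii)] A vertex of $D^\circ$ belongs to no other tile, and all its edges belong to $D$.
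  \item[(iii)] We have $\gamma(D^\circ)\leq 3$.
  \item[(iv)] As $uv$ runs over the edges of $D$ with $z(u)\neq z(v)$, the pair $\{z(u),z(v)\}$ takes at most seven
    values.
  \end{enumerate}
\end{prop}

The fence need not be contained in the tile, and different fences may overlap.

\begin{proof}
  We add diagonals to the faces of $G$ so that every face has three sides. Let $G^+$ be the resulting graph, which has
  vertex set $V$ and may have loops and multiple edges. To an edge $e=uv$ of $G^+$ we associate the chain
  \begin{equation*}
    \hat e=P_u+e+P_v, \qquad \text{for which}\qquad \partial\hat e=z(u)+z(v).
  \end{equation*}
  It vanishes if $e\in F$. Any $1$-cycle $\xi$ has even degree at every vertex, and so
  \begin{equation}
    \label{eq:cycle}
    \xi=\sum_{e\in\xi\setminus F}\hat e .
  \end{equation}

  Let $G^*$ be the graph whose vertices are the faces of $G^+$, with one edge dual to each edge of $G^+$ outside $F$.
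  Its degrees are at most three. It is connected: the boundary of a non-empty proper set of faces is a non-zero cycle,
  and so is not contained in $F$. The forest has $|V|-|Z|$ edges, so by Euler's formula $G^*$ has cycle rank
  $\beta=g+|Z|-1$.

  We cut $\beta$ edges of $G^*$ at their midpoints so as to obtain a spanning tree carrying $2\beta$ loose ends. Suppose
  that a component has $n\geq4$ loose ends. As degrees are at most three, the subtree spanned by these ends has at least
  two branch points, and an edge between two branch points has at least two loose ends on either side. We cut this edge
  too. The two new components have $n_1,n_2\geq3$ loose ends, with $(n_1-2)+(n_2-2)=n-2$. Repeating the operation, we
  end with at most $\max\{1,2\beta-2\}$ components, each having at most three loose ends.

  Each component $K$ defines a tile $D$, made of the vertices and edges of $G$ which lie on the faces in $K$. Let $E_K$
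  be the set of edges of $G^+$ dual to the loose ends of $K$. The fence of $D$ consists of the rays $P_u$ and $P_v$ for
  $uv\in E_K$. Property (i) is clear.

  Let $\xi$ be the boundary of the set of faces $K$. Its edges outside $F$ belong to $E_K$, so by \eqref{eq:cycle} all
  its vertices are on the fence. If a vertex of $D$ also lies on a face outside $K$, then by turning around it we find an
  edge of $\xi$. Hence all the faces around a vertex of $D^\circ$ are in $K$, which proves (ii).

  Let $\Lambda$ be the subspace of the relative homology group $H_1(\Sigma,Z)$ spanned by the classes $[\hat e]$ for
  $e\in E_K$. It has dimension at most three. We claim that $[\hat e]\in\Lambda$ for every edge $e$ of $D$. This is clear
  if $e\in F\cup E_K$. Otherwise, $e$ is dual to an edge of the tree $K$, which separates $K$ into two parts. The boundary
  of one of the parts is null-homologous, and consists of $e$ and of edges of $F\cup E_K$. The claim follows from
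  \eqref{eq:cycle}.

  The boundary map sends $[\hat e]$ to $z(u)+z(v)\in H_0(Z)$, and $\Lambda$ has at most seven non-zero elements. This
  gives (iv). By (ii) and \eqref{eq:cycle}, the natural map $H_1(\Sigma)\to H_1(\Sigma,Z)$ sends $H(D^\circ)$ into
  $\Lambda$. This map is injective because $Z$ is finite, which gives (iii).
\end{proof}

\begin{rema}
  By (ii), a walk can only leave the interior of a tile by stepping on its fence. Consequently:
  \begin{equation}
    \label{eq:connected}
    \parbox{0.8\textwidth}{\emph{a connected set of vertices either lies in the interior of one tile and meets no
        other, or meets the fence of every tile that it meets.}}
  \end{equation}
\end{rema}

We say that the robber is \emph{trapped} if, from some time on, he stays in the interior of a single tile. This is the
case if he is in a tile at a time after which he never stands on its fence.

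\section{Crowded regions are cheap to cut}
\label{sec:crowded}

Our goal in this section is to stop the robber from travelling far through places where many tiles come together.

\subsection{Choice of scales}
\label{sec:scales}

Let $0<a<1$. We fix $b\in(a,1)$, and then $\eta\in(0,\frac14)$ small enough that
\begin{equation}
  \label{eq:kappa}
  \kappa:=\log_2(2-3\eta)>b^2 .
\end{equation}
Implied constants depend only on $a$, $b$ and $\eta$. Until the end of Section \ref{sec:halving}, we assume that $g$ is
large in terms of these parameters. We set
\begin{equation*}
  M=\left\lceil 2^{\,b\sqrt{\log_2 g}}\right\rceil .
\end{equation*}

The set $V$ is a tangle and a single vertex is not. There is therefore a least integer $R\geq1$ such that some ball
$\B_R(p)$ is a tangle, and we fix such a vertex $p$. By minimality of $R$ and Lemma \ref{lemm:genus},
\begin{equation}
  \label{eq:tf}
  \parbox{0.8\textwidth}{\emph{a set of vertices which has diameter smaller than $R$, or is disjoint from $\B_R(p)$, is
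      not a tangle.}}
\end{equation}
The \emph{height} of a vertex $x$ is $h(x)=\dist(p,x)$. Our smallest scale is
\begin{equation*}
  \delta=\lfloor R/M\rfloor .
\end{equation*}
It may be zero, but we always have $\delta<R$ and $\delta+1>R/M$.

\subsection{Crowded vertices and their centres}

We apply Proposition \ref{prop:tiles} to the set $\{p\}$, and call the resulting tiles the \emph{$p$-tiles}.

\begin{defi}
  For $x\in\B_{4R}(p)$, let $\rho(x)$ be the least integer $r\in[\delta,R)$ such that $\B_r(x)$ meets more than $M^2$ of
  the $p$-tiles. If there is no such integer, we set $\rho(x)=R$. The vertex $x$ is \emph{crowded} if $\rho(x)=\delta$,
  and \emph{uncrowded} if $\rho(x)>\delta$.
\end{defi}

These two words only apply to vertices of height at most $4R$.

\begin{lemm}
  \label{lemm:centres}
  There is a set $Z\subset\B_{4R}(p)$ with $|Z|=O(g/M)$ such that $\dist(x,Z)\leq4\rho(x)$ for every
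  $x\in\B_{4R}(p)$.
\end{lemm}

\begin{proof}
  We examine the vertices $x$ with $\rho(x)<R$ in order of non-decreasing $\rho$. We keep $x$ if
  $\dist(x,z)>2\rho(x)+2\rho(z)$ for every vertex $z$ kept earlier. Let $Z'$ be the set of kept vertices, and
  $Z=Z'\cup\{p\}$. A rejected vertex $x$ is within distance $4\rho(x)$ of $Z'$, and a vertex with $\rho(x)=R$ is within
  distance $4\rho(x)$ of $p$.

  The balls $\B_{\rho(z)}(z)$, for $z\in Z'$, are contained in $\B_{5R}(p)$. Two of them are at distance at least
  $2\delta+1>R/M$ from one another. A ray from $p$ therefore meets at most $5M+1$ of these balls. On the other hand, by
  \eqref{eq:connected}, each ball meets the fences of more than $M^2$ of the $p$-tiles. Since there are at most $2(g+1)$
  such tiles,
  \begin{equation*}
    |Z'|\,M^2\leq 12(g+1)(5M+1). \qedhere
  \end{equation*}
\end{proof}

We fix this set $Z$ and apply Proposition \ref{prop:tiles} to it. This gives a second family of $O(g)$ tiles, the
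\emph{$Z$-tiles}. From now on, $z(v)$ is the root of $v$ in the forest grown from $Z$.

\subsection{Cutting the crowded region}

\begin{prop}
  \label{prop:cut}
  A team of $O(g\log g/M)$ cops can ensure the following after a finite time. Unless the robber is caught or trapped,
  every portion of his walk which consists only of crowded vertices has diameter smaller than $R$.
\end{prop}

The proof uses the random partition of Calinescu, Karloff and Rabani \cite{CKR}, whose short analysis we recall.

\begin{proof}
  Crowded vertices are within distance $4\delta$ of $Z$. If $\delta=0$, it is enough to put one cop on each vertex of
  $Z$. We now assume that $\delta\geq1$.

  Pick a uniformly random order on $Z$ and, independently, a uniformly random real number
  $\lambda\in[\frac R8,\frac R4]$. The \emph{colour} of $z\in Z$ is the first element of $Z$ which is within distance
  $\lambda$ of $z$. Two elements of the same colour are at distance at most $\frac R2$.

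  Let $z,z'\in Z$, and list the elements of $Z$ as $w_1,w_2,\ldots$ by non-decreasing distance to $\{z,z'\}$. Suppose
  that $z$ and $z'$ get different colours, and let $w_j$ be the earlier of the two colours in the random order. Then
  $\lambda$ lies between $\dist(w_j,z)$ and $\dist(w_j,z')$, and $w_j$ comes before $w_1,\ldots,w_{j-1}$ in the random
  order. Summing over $j$, we get
  \begin{equation}
    \label{eq:ckr}
    \mathbb{P}(z\text{ and }z'\text{ have different colours})\leq\frac{8\dist(z,z')}{R}\,(1+\log|Z|).
  \end{equation}

  We give each crowded vertex $v$ the colour of $z(v)$. Two crowded vertices of the same colour are at distance at most
  $\frac R2+8\delta<R$. Call an edge \emph{bad} if it joins two crowded vertices of different colours.

  If $u$ and $v$ are adjacent and crowded, then $\dist(z(u),z(v))\leq8\delta+1\leq9R/M$. By \eqref{eq:ckr} and
  Proposition \ref{prop:tiles}(iv), a given $Z$-tile contains a bad edge with probability $O(\log g/M)$. We can
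  therefore fix a colouring for which only $O(g\log g/M)$ of the $Z$-tiles contain a bad edge.

  The team guards all the rays in the fences of these tiles. Once this is done, a robber who crosses a bad edge is in a
  tile whose fence is guarded, so he is caught or trapped. A walk on crowded vertices which uses no bad edge has a single
  colour, and hence diameter smaller than $R$.
\end{proof}

\section{An uncrowded robber is trapped or driven outwards}
\label{sec:attack}

We now show that a robber who stands on an uncrowded vertex can only save himself by moving away from $p$.

\begin{prop}
  \label{prop:attack}
  There is a team of $O(g\log g/M)$ cops, each with a \emph{home} vertex, which has the following property. Suppose
  that, at time $0$, the team is at home and the robber is on an uncrowded vertex $x_0$. Then the team can play so that
  the robber is caught or trapped, unless
  \begin{equation}
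    \label{eq:escape}
    h(x_t)>t-R\qquad\text{for all }0\leq t\leq5R .
  \end{equation}
  If \eqref{eq:escape} holds, then the team is back at home at time $10R$.
\end{prop}

We call this manoeuvre an \emph{attack}, and we say that it \emph{fails} if \eqref{eq:escape} holds. The homes do not
depend on $x_0$. The team has two parts. The \emph{sentries} keep the robber in a small set of tiles until time $5R$.
This set is known at time $0$, and the \emph{runners} go from $p$ to its fences.

\subsection{Times and segments}

We define integers $T_i$, $\delta_i$ and $r_i$ by $T_0=\delta+1$ and
\begin{equation*}
  \delta_i=\lfloor\eta T_i\rfloor,\qquad r_i=T_i-3\delta_i,\qquad T_{i+1}=T_i+r_i .
\end{equation*}
Thus $(2-3\eta)T_i\leq T_{i+1}\leq2T_i$. Let $k$ be the least index with $T_k\geq5R$. Since $T_0>R/M$,
\begin{equation}
  \label{eq:k}
  k\leq\frac{\log_2M}{\kappa}+O(1).
\end{equation}

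Let $0\leq i<k$. Consider a ray in the fence of a $p$-tile or of a $Z$-tile. Starting from its root, we partition its
vertices into consecutive subpaths of $\delta_i+1$ vertices, the last one possibly being shorter. These subpaths are the
\emph{$i$-segments}. They are geodesics of length at most $\delta_i$.

The intersection of a geodesic with a ball of radius $r$ lies in a subpath of length at most $2r$. Since
$\delta_i+1>\eta T_i$, it follows that
\begin{equation}
  \label{eq:few}
  \parbox{0.8\textwidth}{\emph{on any one ray, the number of $i$-segments which meet a given ball of radius $r$ is at
      most $2r/(\eta T_i)+2$.}}
\end{equation}
Let $\mathcal S_i$ be the set of $i$-segments which meet $\B_{14R}(p)$. By \eqref{eq:few}, we have
$|\mathcal S_i|=O(gM)$, and so $|\mathcal S_i|\leq g^2$.

For $A\subset\mathcal S_i$, let $N_i(A)$ be the set of $Z$-tiles whose fence comes within distance $r_i$ of a segment
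of $A$. The $r_i$-neighbourhood of a segment is connected. Hence, by \eqref{eq:connected},
\begin{equation}
  \label{eq:neigh}
  \#\{Z\text{-tiles which come within distance }r_i\text{ of a segment of }A\}\leq|N_i(A)|+|A| .
\end{equation}

\subsection{Placing the sentries}

We set $\Theta=24M\log g$, where $\log$ is the natural logarithm.

\begin{lemm}
  \label{lemm:random}
  One can select $O(g/M)$ of the $Z$-tiles so that the following holds. For any $0\leq i<k$ and any
  $A\subset\mathcal S_i$ with $|N_i(A)|\geq\Theta|A|$, the set $N_i(A)$ contains at least $|A|$ selected tiles.
\end{lemm}

\begin{proof}
  We select each $Z$-tile independently with probability $1/M$. By Markov's inequality, with probability at least
  $\frac12$, the number of selected tiles is at most twice its mean, which is $O(g/M)$.

  Let $A$ be a non-empty set as in the statement. The number of selected tiles in $N_i(A)$ is binomial, with mean
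  $\mu\geq24|A|\log g$. By Chernoff's bound, it is at most $\mu/2$ with probability at most
  $e^{-\mu/8}\leq g^{-3|A|}$. The probability that the conclusion fails for some $i$ and $A$ is therefore at most
  \begin{equation*}
    k\sum_{n\geq1}g^{2n}g^{-3n}\leq\frac{2k}{g}<\frac12 . \qedhere
  \end{equation*}
\end{proof}

For each selected tile $D$, each $0\leq i<k$ and each ray in the fence of $D$, we place one cop on every vertex of the
ray whose index is a multiple of $\delta_i+1$ and is at most $11T_i$. These cops are the \emph{$i$-sentries of $D$}, and
these vertices are their homes. For given $D$ and $i$, there are at most $6(11/\eta+1)$ of them. The total number of
sentries is thus $O(kg/M)=O(g\log g/M)$.

The index of a vertex on a ray from $Z$ is its distance to $Z$. So, for a selected tile $D$,
\begin{equation}
  \label{eq:sentry}
  \parbox{0.8\textwidth}{\emph{any vertex $y$ of the fence of $D$ with $\dist(y,Z)\leq11T_i$ is within distance
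      $\delta_i$ of the home of an $i$-sentry of $D$.}}
\end{equation}

\subsection{Keeping the robber in few tiles}

\begin{lemm}
  \label{lemm:confine}
  For any uncrowded vertex $x_0$, there is a set $\J$ of at most $g/M$ tiles, taken from the two families, with the
  following property. If at time $0$ the robber is on $x_0$ and the sentries are at home, then they can play so that,
  unless he is caught, $x_t$ belongs to a tile of $\J$ for all $0\leq t\leq5R$.
\end{lemm}

\begin{proof}
  We have $T_0\leq\rho(x_0)\leq R$, so there is an index $i_0<k$ such that $T_{i_0}\leq\rho(x_0)<T_{i_0+1}$. By Lemma
  \ref{lemm:centres},
  \begin{equation}
    \label{eq:close}
    \dist(x_0,Z)\leq8T_i\qquad\text{for all }i\geq i_0 .
  \end{equation}
  We construct sets of tiles $\J_{i_0}\subset\cdots\subset\J_k$, depending only on $x_0$, such that a robber who is not
  caught satisfies
  \begin{equation}
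    \label{eq:invariant}
    x_t\text{ belongs to a tile of }\J_i\qquad\text{for all }0\leq t\leq\min\{T_i,5R\}.
  \end{equation}

  \emph{The first set.} Let $\J_{i_0}$ be the set of $p$-tiles which meet $\B_{\rho(x_0)-1}(x_0)$. Since
  $\rho(x_0)-1\geq\delta$, the definition of $\rho$ gives $|\J_{i_0}|\leq M^2$. Any edge used by the robber up to time
  $\rho(x_0)$ has an endpoint in this ball, and so belongs to a tile of $\J_{i_0}$. The same is true of the vertex $x_0$.
  This proves \eqref{eq:invariant} for $i=i_0$.

  \emph{The moves of the $i$-sentries.} Suppose that $\J_i$ has been constructed, with $i_0\leq i<k$. Let $S_i$ be the
  set of $i$-segments of the fences of the tiles of $\J_i$ which meet $\B_{2T_i}(x_0)$. As $h(x_0)\leq4R$ and $T_i<5R$,
  we have $S_i\subset\mathcal S_i$. By \eqref{eq:few},
  \begin{equation}
    \label{eq:Si}
    |S_i|\leq6(4/\eta+2)\,|\J_i| .
  \end{equation}
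  Let $A_i$ be a subset of $S_i$, possibly empty, which is maximal for inclusion subject to
  $|N_i(A_i)|\leq\Theta|A_i|$. Every non-empty $A\subset S_i\setminus A_i$ satisfies $|N_i(A)|>\Theta|A|$, for otherwise
  we could add it to $A_i$. By Lemma \ref{lemm:random} and Hall's marriage theorem, we can assign to the segments
  $\sigma\in S_i\setminus A_i$ pairwise distinct selected tiles $D_\sigma\in N_i(\{\sigma\})$.

  Let $y$ be a vertex of the fence of $D_\sigma$ within distance $r_i$ of $\sigma$. By \eqref{eq:close},
  \begin{equation*}
    \dist(y,Z)\leq r_i+\delta_i+2T_i+8T_i\leq11T_i .
  \end{equation*}
  By \eqref{eq:sentry}, one of the $i$-sentries of $D_\sigma$ can reach the first vertex of $\sigma$ by time
  $r_i+2\delta_i$. By Lemma \ref{lemm:guard}, this sentry guards $\sigma$ from time $r_i+3\delta_i=T_i$ on. No sentry is
  used twice, since the tiles $D_\sigma$ are distinct and each index $i$ has its own sentries. Hence all the segments of
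  $S_i\setminus A_i$ are guarded from time $T_i$ to time $5R$.

  \emph{The next set.} We obtain $\J_{i+1}$ by adding to $\J_i$ all the $Z$-tiles which come within distance $r_i$ of a
  segment of $A_i$.

  Let $T_i<t\leq\min\{T_{i+1},5R\}$, and suppose that $x_t$ is in no tile of $\J_i$. Let $s$ be the last time before $t$
  at which the robber was in a tile $D\in\J_i$. Then $s\geq T_i$ by \eqref{eq:invariant}. As $x_{s+1}\notin D$, the
  vertex $x_s$ is on the fence of $D$. As $s\leq2T_i$, it lies on a segment $\sigma\in S_i$. The robber was not caught at
  time $s$, so $\sigma\in A_i$. Since $t-s\leq r_i$, any $Z$-tile containing $x_t$ belongs to $\J_{i+1}$. This proves
  \eqref{eq:invariant} for $i+1$.

  \emph{The count.} By \eqref{eq:neigh} and \eqref{eq:Si},
  \begin{equation*}
    |\J_{i+1}|\leq|\J_i|+(\Theta+1)|S_i|=O(M\log g)\,|\J_i| .
  \end{equation*}
  Together with \eqref{eq:k}, this gives
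  \begin{equation*}
    \log_2|\J_k|\leq2\log_2M+k\bigl(\log_2M+O(\log\log g)\bigr)\leq\left(\frac{b^2}{\kappa}+o(1)\right)\log_2g .
  \end{equation*}
  By \eqref{eq:kappa}, and because $M=g^{o(1)}$, we have $|\J_k|\leq g/M$ for large $g$. Since $T_k\geq5R$, we can take
  $\J=\J_k$.
\end{proof}

\subsection{Closing the fences}

\begin{proof}[Proof of Proposition \ref{prop:attack}]
  The team consists of the sentries and of $54\lceil g/M\rceil$ runners, whose home is $p$. The sentries play as in
  Lemma \ref{lemm:confine}. The fences of the tiles of $\J$ consist of at most $6g/M$ rays, each starting in
  $\B_{4R}(p)$. At time $0$, we assign nine runners to each of these rays, and they play as in Lemma \ref{lemm:relay}.

  Suppose that \eqref{eq:escape} does not hold, so that $s-h(x_s)\geq R$ for some $s\leq5R$. The quantity $t-h(x_t)$ is
  non-decreasing in $t$, and hence $t\geq h(x_t)+R$ for all $t\geq s$. In this case the runners keep to their strategy
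  for ever. From time $s$ on, the robber is then caught if he stands on the fence of a tile of $\J$. But at time $s$ he
  is in such a tile, unless he has already been caught. He is therefore caught or trapped.

  If \eqref{eq:escape} holds, then the cops know it at time $5R$. Each of them has made at most $5R$ moves, and can be
  home by time $10R$.
\end{proof}

\section{The cop number is sublinear in the genus}
\label{sec:end}

It remains to combine the two previous sections with the choice of the scale $R$, and to argue by induction on the
genus.

\subsection{Halving the genus}
\label{sec:halving}

If the robber is never caught, let $U_\infty$ be the set of vertices that he visits infinitely often. He stays in
$U_\infty$ from some time on, and $G[U_\infty]$ is connected.

\begin{prop}
  \label{prop:halve}
  A team of $O(g\log g/M)$ cops can play so that either the robber is caught, or $U_\infty$ is not a tangle.
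\end{prop}

\begin{proof}
  We use the team of Proposition \ref{prop:cut} and three copies of the team of Proposition \ref{prop:attack}. We wait
  until the conclusion of Proposition \ref{prop:cut} is in force and the three copies are at home. The cops then play in
  two phases.
  \begin{itemize}
  \item The first phase lasts until the robber is at a height greater than $4R$. If he stands on an uncrowded vertex
    during this phase, then the first copy launches an attack on the first such occasion.
  \item In the second phase, an attack is launched whenever the robber is on an uncrowded vertex of height between $3R$
    and $4R$, and no attack of this phase is under way. The second and third copies take turns.
  \end{itemize}
  A failed attack is under way for $5R$ steps, and its team needs at most $5R$ more to get home. So the copy whose turn
  it is will always be ready.

  If the robber is trapped, then $\gamma(U_\infty)\leq3\leq\frac g2$ by Proposition \ref{prop:tiles}(iii). We may
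  therefore assume that he is neither caught nor trapped. In particular, every attack fails. By \eqref{eq:escape} with
  $t=5R$, every attack ends with the robber at a height greater than $4R$.

  Suppose that the first phase never ends. Then no attack is launched, so the robber only visits crowded vertices. By
  Proposition \ref{prop:cut}, the set $U_\infty$ has diameter smaller than $R$. By \eqref{eq:tf}, it is not a tangle.

  Suppose now that the second phase takes place. At its start, and at the end of each of its attacks, the robber is at a
  height greater than $4R$. In order to get below height $3R$ from there, he must follow a walk from height $4R$ to
  height $3R$ which stays between these two heights. This walk has diameter at least $R$, so by Proposition
  \ref{prop:cut} it contains an uncrowded vertex. A new attack is thus launched before he gets below height $3R$.

  Let us count time from the launch of such an attack. For $0\leq t\leq5R$, we have both
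  \begin{equation*}
    h(x_t)\geq3R-t\qquad\text{and}\qquad h(x_t)>t-R ,
  \end{equation*}
  and adding these inequalities gives $h(x_t)>R$. It follows that the robber never enters $\B_R(p)$ during the second
  phase. By \eqref{eq:tf} again, $U_\infty$ is not a tangle.
\end{proof}

\subsection{The induction}

\begin{theo}
  \label{theo:main}
  For any real number $0<a<1$, there is a constant $C_a$ such that every connected graph $G$ of Euler genus at most
  $g$, with $g\geq2$, satisfies
  \begin{equation*}
    c(G)\leq C_a\,g\,2^{-a\sqrt{\log_2g}} .
  \end{equation*}
\end{theo}

\begin{proof}
  Let $\bar c(g)$ be the supremum of the cop numbers of connected graphs of Euler genus at most $g$. It is finite for
  each $g$, by the linear bounds of \cite{Q,CFJT}. We set $\varphi(g)=g\,2^{-a\sqrt{\log_2g}}$, which is increasing for
  real $g\geq2$.

  Let $G$ have Euler genus exactly $g$, with $g$ large. Since $b>a$, the team of Proposition \ref{prop:halve} has at
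  most $\varphi(g)$ cops. We add a second team of $\bar c(\lfloor g/2\rfloor)$ cops, who play as follows.

  They go cyclically through the finite list of sets $U\subset V$ such that $G[U]$ is connected and $U$ is not a tangle.
  By Lemma \ref{lemm:genus}, they have a winning strategy on each of the graphs $G[U]$. When the turn of $U$ comes, they
  walk to the starting positions of this strategy, and follow it for as long as the robber is in $U$. As soon as he is
  outside $U$, they pass to the next set. Each such attempt takes a finite time.

  Suppose that the robber is never caught. Then every set of the list is tried infinitely often. By Proposition
  \ref{prop:halve}, the set $U_\infty$ is on the list. It is therefore tried at a time after which the robber never leaves
  it, and he is caught, which is a contradiction. We have proved that
  \begin{equation}
    \label{eq:rec}
    c(G)\leq\bar c(\lfloor g/2\rfloor)+\varphi(g).
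  \end{equation}

  The ratio $\varphi(g/2)/\varphi(g)$ tends to $\frac12$. We can thus choose $g_0\geq4$, depending only on $a$, such that
  \eqref{eq:rec} and $\varphi(g/2)\leq\frac23\varphi(g)$ hold for all $g>g_0$. Let $C_a\geq3$ be such that
  $\bar c(g)\leq C_a\varphi(g)$ for $2\leq g\leq g_0$. We prove the same inequality for $g>g_0$ by induction. Graphs of
  Euler genus smaller than $g$ are covered by the induction hypothesis, because $\varphi$ is increasing. For a graph of
  Euler genus exactly $g$, inequality \eqref{eq:rec} gives
  \begin{equation*}
    c(G)\leq\tfrac23C_a\varphi(g)+\varphi(g)\leq C_a\varphi(g). \qedhere
  \end{equation*}
\end{proof}

\end{document}
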